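\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title{Growth rates of normal and subnormal subgroups in free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F_m$ be the free group of rank $m\ge 2$. We (1) prove that for every $\ell\ge1$ the exponential growth rates of the nontrivial $\ell$-subnormal subgroups of $F_m$ are exactly the numbers in $((2m-1)^{2^{-\ell}},\,2m-1]$; (2) show that any subgroup $H\le F_m$ with growth rate $\alpha_H$ has normal subgroups of all growth rates in $(\sqrt{\alpha_H},\alpha_H]$; (3) prove that the spectral radii of $k$-regular Cayley graphs fill the segment $[2\sqrt{k-1}/k,\,1]$ for every $k\ge3$; and (4) give an example where a normal subgroup of $H$ has growth rate exactly $\sqrt{\alpha_H}$.
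\end{abstract}

{\bf Key words:} free group, subnormal subgroup, growth rate, cogrowth, spectral radius, wreath product.

\medskip

{\bf AMS Mathematical Subject Classification:} 20E05, 20E15, 20F69, 20E22, 05C81.

\section{Introduction}

A subgroup $N$ of a group $G$ is {\it $\ell$-subnormal} if it is the last term of a series $G=H_0\triangleright H_1\triangleright\dots\triangleright H_\ell=N$, in which equal terms are allowed. Throughout the paper, $F=F_m$ is a free group with a fixed basis of $m\ge2$ elements, and $|w|$ is the length of $w\in F$ in this basis. The {\it growth rate} of a subgroup $H\le F$ is
$$\alpha_H=\lim_{n\to\infty}\#\{h\in H\mid |h|\le n\}^{1/n}.$$
Olshanskii \cite[Theorem 1.5]{O} proved that this limit always exists. Clearly $1\le\alpha_H\le 2m-1$. He also found the infimum of the growth rates of subnormal subgroups; for $\ell=1$, the strict inequality below is due to Grigorchuk \cite{Gr}.

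\begin{theorem}[Olshanskii {\cite[Theorem 1.8]{O}}]\label{ols}
Every nontrivial $\ell$-subnormal subgroup $N$ of $F_m$ satisfies $\alpha_N>(2m-1)^{2^{-\ell}}$, and this bound is the infimum of such numbers $\alpha_N$.
\end{theorem}

Which numbers above the infimum actually occur? Without any normality requirement, the answer is known: Louvaris, Wise and Yehuda \cite{LWY} realized every number in $[1,2m-1]$ as the growth rate of a subgroup (see also \cite{CLWY,T}). For normal subgroups, the extreme values have been studied extensively (see \cite{JM,MYJ,C}). Concerning the values in between, the strongest results known to us are those of Kassabov and Pak \cite{KP}, stated in the equivalent language of spectral radii: there are continuum many values, and none of them, except possibly the value for the free group itself, is isolated. We know of no earlier proof that these values are dense in some interval. Our main theorem gives the complete answer for every $\ell$.

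\begin{theorem}\label{main}
Let $m\ge2$ and $\ell\ge1$. A real number $\alpha$ is the growth rate of a nontrivial $\ell$-subnormal subgroup of $F_m$ if and only if
$$(2m-1)^{2^{-\ell}}<\alpha\le 2m-1.$$
In particular, the growth rates of the nontrivial normal subgroups of $F_m$ fill the interval $(\sqrt{2m-1},\,2m-1]$.
\end{theorem}

The necessity is the inequality of Theorem \ref{ols}. The sufficiency comes from a statement about arbitrary subgroups, finitely generated or not. All lengths in it are measured in $F_m$.

\begin{theorem}\label{rel}
For every subgroup $H\le F_m$ and every $\alpha\in(\sqrt{\alpha_H},\alpha_H]$, there is a normal subgroup $N$ of $H$ with $\alpha_N=\alpha$.
\end{theorem}

Applying it repeatedly, one can prescribe the growth along a whole series.

\begin{coro}\label{series}
Let $\alpha_0=2m-1$ and $\sqrt{\alpha_{i-1}}<\alpha_i\le\alpha_{i-1}$ for $i=1,\dots,\ell$. Then there is a series $F_m\triangleright H_1\triangleright\dots\triangleright H_\ell$ with $\alpha_{H_i}=\alpha_i$ for every $i$.
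\end{coro}

The method also applies to random walks. The {\it spectral radius} of a symmetric probability measure $\mu$ on a group is $\lim_{n\to\infty}\mu^{*2n}(1)^{1/2n}$. That of a Cayley graph is the spectral radius of the uniform measure on its symmetric generating set. Denote by $\K$ the class of finitely generated groups having a subgroup of finite index that embeds in a direct product of finitely many free groups.

\begin{theorem}\label{spec}
Let $\mu$ be a finitely supported symmetric probability measure with spectral radius $\rho_0$ on a group $G\in\K$, and let $E\subset G\setminus\{1\}$ be finite. For every $\rho\in[\rho_0,1]$, there is a normal subgroup $M$ of $G$ such that $M\cap E=\emptyset$ and the image of $\mu$ on $G/M$ has spectral radius $\rho$.
\end{theorem}

\begin{coro}\label{cayley}
For $k\ge3$, the set of spectral radii of $k$-regular Cayley graphs is $[2\sqrt{k-1}/k,\,1]$. Hence every number in $(0,1]$ is the spectral radius of a Cayley graph of a finitely generated group.
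\end{coro}

The last assertion answers a question recorded as open in \cite[\S1.3]{KP}. Transcendental spectral radii were first found in \cite{KP,BO}.

Every nontrivial normal subgroup $N$ of $H$ satisfies $\alpha_N\ge\sqrt{\alpha_H}$ (see the remark in \cite[Section 5]{O}), so Theorem \ref{rel} can miss only one value. The inequality is strict if $H$ is non-cyclic and $\sum_{h\in H}\alpha_H^{-|h|}=\infty$ \cite[Section 8]{MYJ}, in particular, if $H$ is non-cyclic and finitely generated. For such $H$, the interval in Theorem \ref{rel} is thus the exact answer. We do not decide for every $H$ whether the remaining value occurs, but we show that it can. Here $\la w\ra^H$ denotes the normal closure of $w$ in $H$.

\begin{theorem}\label{endp}
Let $m\ge3$, let $x$ be a free generator of $F_m$, and let $H=\la x\ra^{F_m}$. For all sufficiently large $d$, the subgroup $N=\la x^d\ra^H$ has growth rate $\sqrt{\alpha_H}$.
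\end{theorem}

Section \ref{count} contains two uniform counting estimates based on Haagerup's inequality \cite{H}.

The main construction is in Section \ref{almost}. We find finitely many homomorphic images of a free group, each of which is almost amenable, while together they behave almost like the free group. Adding them one at a time changes the norm of a convolution operator by small steps, and this proves Theorem \ref{spec} in Section \ref{inter}. The general plan of small steps followed by a limit was used for arbitrary subgroups in \cite{LWY,CLWY}, where the steps are different and do not preserve normality. Diagonal products were applied to spectral radii in \cite{KP}. The idea of placing two finite groups far from each other in a wreath product comes from Brieussel and Zheng \cite{BZ}. Our upper bound for norms is a form of amenability at infinity; see Ozawa \cite{Oz} for its relation to convergence of spectral radii.

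In Section \ref{presc} we pass from norms to growth rates and prove Theorems \ref{rel} and \ref{main}. Theorem \ref{endp} is proved in Section \ref{left}.

\section{Norms and numbers of reduced paths.}\label{count}

Let $\lambda=\lambda_G$ be the left regular representation of a group $G$. We identify a finitely supported function $f:G\to[0,\infty)$ with an element of the group ring and put
$$|f|=\sum_g f(g),\qquad \|f\|_G=\Big\|\sum_g f(g)\lambda(g)\Big\|.$$
For a normal subgroup $M$, we write $\|f\|_{G/M}$ for the norm of the image of $f$ in the group ring of $G/M$. The following facts are standard.
\begin{itemize}
\item[(N1)] If $\psi:G\to P$ is a homomorphism with kernel $M$, then the operator $\sum f(g)\lambda_P(\psi(g))$ has norm $\|f\|_{G/M}$.
\item[(N2)] The norm $\|f\|_G$ does not decrease when the coefficients of $f$ increase. We have $\|f\|_G\le|f|$, with equality if $G$ is finite.
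\item[(N3)] If $f(g)=f(g^{-1})$ for all $g$, then $\|f\|_G$ is both the limit and the supremum of the numbers $f^{*2k}(1)^{1/2k}$.
\end{itemize}
Haagerup's inequality \cite[Lemma 1.4]{H} says that $\|f\|_F\le(n+1)\|f\|_2$ if $f$ is supported on the words of length $n$ in $F$.

The coset graph $\Gamma_K$ of a subgroup $K\le F$ has vertices $Kg$ and, for each basis letter or its inverse $x$, an edge from $Kg$ to $Kgx$ labeled by $x$. A path is {\it reduced} if no edge in it is followed by the inverse edge. We write $|\gamma|$ for the length of a path $\gamma$.

\begin{lemma}\label{paths}
(1) For every $K\le F$, at most $(n+1)^2\alpha_K^n$ reduced paths of length $n$ join two given vertices of $\Gamma_K$.

(2) If $K$ is the union of subgroups $K_1\le K_2\le\dots$, then $\alpha_K=\sup_i\alpha_{K_i}$.
\end{lemma}

\begin{proof}
(1) Let $S\ne\emptyset$ be the set of labels of such paths from $Kg$ to $Kg'$. Let $\mu$ and $\check\mu$ be the uniform probability measures on $S$ and $S^{-1}$. The probability measure $\nu=(\mu*\check\mu)^{*k}$ is supported on elements of $g^{-1}Kg$ of length at most $2kn$. By Haagerup's inequality,
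$$\|\nu\|_2^2\le\|\mu\|_F^{4k}\le\big((n+1)^2/\#S\big)^{2k}.$$
By the Cauchy--Schwarz inequality, the support of $\nu$ has at least $(\#S/(n+1)^2)^{2k}$ elements. Conjugate subgroups have equal growth rates, so letting $k\to\infty$ gives $\alpha_K^n\ge\#S/(n+1)^2$.

(2) All elements of length $n$ in $K$ lie in one $K_i$. By (1), their number is at most $(n+1)^2(\sup_i\alpha_{K_i})^n$.
\end{proof}

\begin{lemma}\label{sphere}
Let $N$ be a normal subgroup of $H\le F$, and let $S_j$ be the sum of all elements of length $j$ in $H$. Then
$$\|S_j\|_{H/N}\le(j+1)^3\beta^j,\quad\text{where }\ \beta=\max(\alpha_N,\sqrt{\alpha_H}).$$
\end{lemma}

\begin{proof}
We count the tuples $(h_1,\dots,h_k)$ of elements of length $j$ in $H$ whose product lies in $N$. Let $w_i$ be the reduced form of $h_1\cdots h_i$, with $w_0$ empty. The word $w_i$ results from $w_{i-1}$ by deleting the last $c_i$ letters and appending $j-c_i$ letters, where $0\le c_i\le j$.

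Fix $c_1,\dots,c_k$; there are at most $(j+1)^k$ choices. They determine $t=|w_k|$. They also determine the number $l_i\le j$ of letters which are appended at step $i$ and deleted later. These are the last $l_i$ letters of $w_i$, and the other letters appended at step $i$ occupy known positions in $w_k$. We have $\sum l_i=\sum c_i=(kj-t)/2$.

By Lemma \ref{paths}, there are at most $(t+1)^2\alpha_N^t$ choices for $w_k$. Given $w_k$ and $w_{i-1}$, the word $w_i$ is known except for its last $l_i$ letters. They label a reduced path in $\Gamma_H$ from a known vertex to the vertex $H$, so there are at most $(j+1)^2\alpha_H^{l_i}$ choices for them. The words $w_i$ determine the tuple. Hence there are at most $(j+1)^{3k}(kj+1)^2\beta^{kj}$ tuples, and it remains to apply (N3).
\end{proof}

\section{Almost amenable images of a free group.}\label{almost}

In this section and the next one, $\Phi$ is a free group with a two-element basis $Y$, and it acts on the left. A {\it path} in a $\Phi$-set $\Omega$ consists of letters $y_1,\dots,y_s\in Y^{\pm1}$ and points $\omega_0,\dots,\omega_s$ with $\omega_i=y_i\omega_{i-1}$. It is reduced if the word $y_s\cdots y_1$ is reduced. A {\it peak} of a function $\sigma:\Omega\to\mathbb Z$ is a reduced path such that $\sigma$ strictly increases at its first step and strictly decreases at its last step.

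\begin{lemma}\label{orient}
Let $k,n,T$ be positive integers, and let $\sigma_1,\dots,\sigma_k$ be integer-valued functions on a $\Phi$-set $\Omega$. Suppose that

(i) no $\sigma_i$ has a peak of length at most $2T$;

(ii) on every reduced path of length $n$, some $\sigma_i$ is non-constant.

\noindent Then there are unit vectors $\zeta_\omega\in\ell^2(\Phi)$, $\omega\in\Omega$, such that
$$\|\zeta_{y\omega}-\lambda(y)\zeta_\omega\|^2\le(4k+2)/T\quad\text{for all }y\in Y^{\pm1},\ \omega\in\Omega.$$
\end{lemma}

\begin{proof}
Fix $\omega$. Consider the tree with vertex set $\Phi$ and edges from $g$ to $yg$, and transfer the functions to it by the map $g\mapsto g\omega$. Conditions (i) and (ii) hold in this tree.

For an oriented edge $e$, let $d_i(e)\le\infty$ be the least length of a reduced path that starts with $e$ and ends with a step strictly decreasing $\sigma_i$. Then:
\begin{itemize}
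\item[(A)] $d_i(e')\le d_i(e)+1$ if $e'e$ is a reduced path.
\item[(B)] The inequalities $d_i(e)\le T$ and $d_i(e')\le T$ cannot both hold if $e'=e^{-1}$, or if $e\ne e'$ have the same origin.
\end{itemize}
Indeed, in (B) the union of the two paths would be a peak of length at most $2T$.

Fix $t\in\{1,\dots,T\}$. For a pair of edges $\{e,e^{-1}\}$, take the least $i$ such that one of $d_i(e),d_i(e^{-1})$ is at most $t$, and put an arrow along the edge for which this holds. By (B), that edge is unique. If there is no such $i$, put no arrow. Every edge on which some $\sigma_i$ is non-constant gets an arrow. So by (ii), the set $K(g)$ of vertices joined to $g$ by paths without arrows is finite.

Call $g$ {\it $t$-regular} if $d_i(e)\ne t$ for all $i$ and all edges $e$ starting at $g$. By (B), a given vertex fails to be $t$-regular for at most $k$ values of $t$.

We claim that {\it if an arrow leaves a $t$-regular vertex $g$, then all other edges at $g$ carry arrows pointing to $g$.} Let $i$ be the least index such that $d_i(e_0)\le t$ for some edge $e_0$ starting at $g$. By regularity, $d_i(e_0)\le t-1$. If $e\ne e_0$ starts at $g$, then $d_i(e^{-1})\le t$ by (A). So this edge carries an arrow, defined by an index $j\le i$. If the arrow left $g$, we would have $d_j(e)\le t$. Then $j=i$ by the choice of $i$, contrary to (B). The claim follows.

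For a vertex $g$, define a sequence $g_0=g,g_1,\dots$ as follows. If exactly one arrow leaves $g_s$, then $g_{s+1}$ is its end; otherwise $g_{s+1}=g_s$. Let $\nu_{g,t}$ be the average of the uniform probability measures on $K(g_0),\dots,K(g_{T-1})$.

Suppose $g$ and $g'$ are adjacent and $t$-regular. If the edge between them has an arrow, say from $g$ to $g'$, then $g_1=g'$ by the claim. Hence $\|\nu_{g,t}-\nu_{g',t}\|_1\le2/T$. If it has no arrow, then by the claim no arrow leaves $g$ or $g'$. Since $K(g)=K(g')$, we get $\nu_{g,t}=\nu_{g',t}$. Thus the averages $\nu^\omega_g=\frac1T\sum_{t=1}^T\nu_{g,t}$ satisfy
$$\|\nu_g^\omega-\nu_{g'}^\omega\|_1\le\frac2T+2\cdot\frac{2k}{T}$$
for all adjacent $g,g'$.

The automorphism $g\mapsto gy$ of the tree carries the functions defined by $y\omega$ to those defined by $\omega$. Therefore $\nu_1^{y\omega}(g)=\nu_y^\omega(gy)$. Put $\zeta_\omega(g)=\nu_1^\omega(g^{-1})^{1/2}$. Then
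$$\zeta_{y\omega}(g)^2=\nu_y^\omega(g^{-1}y),\qquad(\lambda(y)\zeta_\omega)(g)^2=\nu_1^\omega(g^{-1}y).$$
The lemma follows because $(\sqrt a-\sqrt b)^2\le|a-b|$ for $a,b\ge0$.
\end{proof}

The class $\K$ contains the finitely generated virtually free groups. It is closed under taking finitely generated subgroups, finite direct products, and overgroups of finite index. In particular, if $D\in\K$, then the wreath product $D\wr\mathrm{Sym}(d)=D^d\rtimes\mathrm{Sym}(d)$ is in $\K$.

\begin{lemma}\label{factors}
For every $\eta>0$, there are groups $P_1,\dots,P_r\in\K$ and homomorphisms $\varphi_j:\Phi\to P_j$ with the following properties.

(a) For each $j$, there is a unit vector $\xi_j\in\ell^2(P_j)$ such that $\|\lambda(\varphi_j(y))\xi_j-\xi_j\|\le\eta$ for all $y\in Y^{\pm1}$.

(b) Let $P=P_1\times\dots\times P_r$ and $\varphi=(\varphi_1,\dots,\varphi_r)$. There are unit vectors $\zeta_p\in\ell^2(\Phi)$, $p\in P$, such that $\|\zeta_{\varphi(y)p}-\lambda(y)\zeta_p\|\le\eta$ for all $y\in Y^{\pm1}$ and $p\in P$.
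\end{lemma}

\begin{proof}
Choose $n\ge3$ with $(2n+2)\pi^2/(4(n-2)^2)\le\eta^2$. There will be one factor for each of the $r=4\cdot3^{n-1}$ reduced words of length $n$. Put $k=(2n+2)r$ and choose $T$ with $(4k+2)/T\le\eta^2$. Let $w\mapsto\bar w$ be a homomorphism of $\Phi$ to a finite group $Q$ which kills no nontrivial word of length at most $2T$.

Let $A$ and $B$ be elementary abelian $2$-groups with bases $\{a_q\}_{q\in Q}$ and $\{b_q\}_{q\in Q}$. Form the virtually free group
$$D=(A*B)\rtimes Q,\qquad q^{-1}a_{q'}q=a_{q'q},\quad q^{-1}b_{q'}q=b_{q'q}.$$
We write $a$ and $b$ for the basis elements indexed by the identity of $Q$.

\medskip
{\bf The group associated with a word.} Let $u=y_n\cdots y_1$ be reduced. Take the set $V=\{v_i^+,v_i^-\mid0\le i\le n\}$ and call $i$ the {\it level} of $v_i^\pm$. Put
$$y_iv_{i-1}^+=v_i^+,\qquad y_iv_i^-=v_{i-1}^-\qquad(1\le i\le n).$$
For $y\in Y$, each maximal power of $y$ in $u$ gives two oppositely directed segments of $y$-edges, which occupy the same interval of levels. Close them into a cycle by two more $y$-edges, one inside each of the two extreme levels. Different maximal powers of $y$ give disjoint cycles. Let $y$ fix all the remaining vertices. We obtain an action of $\Phi$ on $V$ in which every letter changes the level by at most $1$.

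Label the edge from $v$ to $yv$ by $c(y,v)=\bar y\in D$, with two exceptions:
$$c(y_1,v_0^+)=\bar y_1a,\qquad c(y_n,v_{n-1}^+)=\bar y_nb.$$
We call these two edges {\it marked} and give their inverses the inverse labels. Then
$$y(v,g)=(yv,\,c(y,v)g)$$
defines an action of $\Phi$ on $V\times D$. It commutes with the right multiplications by $D$. Let $P_u$ be the group of all permutations of $V\times D$ commuting with these multiplications. Then $P_u\cong D\wr\mathrm{Sym}(2n+2)\in\K$, and the action is a homomorphism $\varphi_u:\Phi\to P_u$.

\medskip
{\bf Property (a).} The finite subsets $AQ$ and $BQab$ of $D$ are disjoint. Let $\xi'$ and $\xi''$ be their characteristic functions, normalized in $\ell^2(D)$. They are invariant under left multiplication by $AQ$ and by $BQ$, respectively.

For a vertex $v$ of level $i$, put $\theta_v=0$ if $i=0$, $\theta_v=\pi/2$ if $i=n$, and $\theta_v=\frac\pi2\cdot\frac{i-1}{n-2}$ otherwise. Let $\xi_v=\xi'\cos\theta_v+\xi''\sin\theta_v$. Both ends of the first marked edge have $\xi_v=\xi'$, and both ends of the second one have $\xi_v=\xi''$. Hence $\lambda(c(y,v))\xi_v=\xi_v$ for all $y$ and $v$.

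An element $p\in P_u$ maps $V\times\{1\}$ onto a set of the form $\{(v,g_v(p))\mid v\in V\}$. Every tuple in $D^V$ arises from exactly $(2n+2)!$ elements $p$, and
$$g_{yv}(\varphi_u(y)p)=c(y,v)g_v(p).$$
So $\xi(p)=((2n+2)!)^{-1/2}\prod_v\xi_v(g_v(p))$ is a unit vector in $\ell^2(P_u)$, and
$$\la\lambda(\varphi_u(y))\xi,\xi\ra=\prod_v\la\lambda(c(y,v))\xi_v,\xi_{yv}\ra=\prod_v\cos(\theta_v-\theta_{yv})\ge1-\frac12\sum_v(\theta_v-\theta_{yv})^2.$$
Thus $\|\lambda(\varphi_u(y))\xi-\xi\|^2\le(2n+2)\pi^2/(4(n-2)^2)\le\eta^2$.

\medskip
{\bf Property (b).} Write the points of $V\times D$ as $(v,qw)$ with $q\in Q$ and $w\in A*B$. Let $\sigma(v,qw)$ be the number of syllables in the normal form of $w$.

A step along an unmarked edge does not change $w$. A step along the first marked edge, in either direction, multiplies $w$ on the left by $a_q$, where $q$ is the $Q$-coordinate of the end of the step lying over $v_0^+$. The same holds for the second marked edge, with $b_q$ and $v_{n-1}^+$.

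Consider a reduced path of length at most $2T$ in $V\times D$. Its points have pairwise distinct $Q$-coordinates, by the choice of $Q$. Two crossings of the first marked edge cannot use the same visit to $v_0^+$, since the path is reduced; similarly for the second one. So all the basis elements $a_q,b_q$ used along the path are distinct.

Suppose $\sigma$ increases at some step. Then the leftmost syllable of $w$ becomes a single basis element. From then on, the leftmost syllable is always a product of a nonempty set of basis elements already used. Indeed, a new basis element either joins this set or starts a new syllable. Hence $\sigma$ never decreases afterwards. Thus $\sigma$ has no peaks of length at most $2T$.

Now consider a path with letters $y_1,\dots,y_n$ starting over $v_0^+$. Its first step multiplies $w$ by a basis element of $A$, its last step multiplies $w$ by a basis element of $B$, and the other steps do not change $w$. If the first step preserves $\sigma$, then the leftmost syllable after this step lies in $A$, and so the last step increases $\sigma$. Hence $\sigma$ is non-constant on this path.

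Finally, let $\Phi$ act on $P=\prod_uP_u$ by left multiplication via $\varphi$. For $p=(p_u)\in P$, define the $k$ functions
$$\sigma_{u,v}(p)=\sigma(p_u(v,1)).$$
The maps $p\mapsto p_u(v,1)$ are $\Phi$-equivariant, so condition (i) of Lemma \ref{orient} holds. Given a reduced path from $p$ with letters $y_1,\dots,y_n$, take $u=y_n\cdots y_1$ and choose $v$ so that $p_u(v,1)$ lies over $v_0^+$. Then $\sigma_{u,v}$ is non-constant on the path, which is condition (ii). Now (b) follows from Lemma \ref{orient} and the choice of $T$.
\end{proof}

\section{Intermediate values of norms.}\label{inter}

Every group $G\in\K$ embeds in $\Phi\wr\mathrm{Sym}(d)$ for some $d$. Indeed, a subgroup of some finite index $s$ in $G$ embeds in a direct power $\Phi^t$. The Kaloujnine--Krasner embedding then places $G$ in $\Phi^t\wr\mathrm{Sym}(s)\le\Phi\wr\mathrm{Sym}(st)$. In particular, $G$ is residually finite.

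\begin{lemma}\label{ivt}
Let $G\in\K$, let $f\ge0$ be a finitely supported function on $G$, and let $E\subset G\setminus\{1\}$ be finite. Suppose $\|f\|_G\le c\le|f|$ and $\varepsilon>0$. Then there is a normal subgroup $M$ of $G$ such that
$$G/M\in\K,\qquad M\cap E=\emptyset,\qquad c\le\|f\|_{G/M}\le c+\varepsilon.$$
\end{lemma}

\begin{proof}
Assume that $G\le W=\Phi\wr\mathrm{Sym}(d)$. For $g=(w_1,\dots,w_d)\tau\in W$, put $l(g)=\sum|w_i|$. Choose $\eta>0$ with $\eta\sum_gf(g)l(g)\le\varepsilon$, and apply Lemma \ref{factors}. The maps $\varphi_j$ and $\varphi$ induce homomorphisms
$$\psi_j:W\to W_j=P_j\wr\mathrm{Sym}(d),\qquad\psi:W\to P\wr\mathrm{Sym}(d),$$
and $\ker\psi=\bigcap_j\ker\psi_j$.

Let $M_0$ be a normal subgroup of finite index in $G$ disjoint from $E$. Put $M_j=M_{j-1}\cap\ker\psi_j$ for $j=1,\dots,r$. Then $G/M_j$ embeds in $(G/M_0)\times W_1\times\dots\times W_j$, and so it belongs to $\K$. We will show that
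\begin{equation}\label{chain}
\|f\|_{G/M_0}=|f|,\quad\|f\|_{G/M_j}\ge\|f\|_{G/M_{j-1}}-\varepsilon,\quad\|f\|_{G/M_r}\le\|f\|_G+\varepsilon.
\end{equation}
Then the first $M_j$ with $\|f\|_{G/M_j}\le c+\varepsilon$ has all the required properties.

The first relation in (\ref{chain}) holds by (N2). For the second one, define a unit vector in $\ell^2(W_j)$ by
$$\Xi((p_1,\dots,p_d)\tau)=(d!)^{-1/2}\prod_i\xi_j(p_i).$$
It is invariant under $\mathrm{Sym}(d)$. By property (a) and the triangle inequality, $\|\lambda(\psi_j(g))\Xi-\Xi\|\le\eta\,l(g)$. By (N1), the operator
$$\sum_gf(g)\,\lambda(gM_{j-1})\otimes\lambda(\psi_j(g))$$
on $\ell^2(G/M_{j-1})\otimes\ell^2(W_j)$ has norm $\|f\|_{G/M_j}$. Applying it to the vectors $v\otimes\Xi$ with $\|v\|=1$, we obtain the second relation.

For the third one, let $U=(G/M_0)\times(P\wr\mathrm{Sym}(d))$. The natural homomorphism $\chi:G\to U$ has kernel $M_r$. If the second coordinate of $u\in U$ is $(p_1,\dots,p_d)\tau$, define a unit vector $Z_u\in\ell^2(W)$ by
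$$Z_u((w_1,\dots,w_d)\tau')=(d!)^{-1/2}\prod_i\zeta_{p_i}(w_i).$$
This assignment commutes with left multiplication by $\mathrm{Sym}(d)$. So property (b) gives $\|Z_{\chi(g)u}-\lambda_W(g)Z_u\|\le\eta\,l(g)$ for $g\in G$. Therefore the isometry $J:\delta_u\mapsto\delta_u\otimes Z_u$ from $\ell^2(U)$ to $\ell^2(U\times W)$ satisfies
$$\big\|J\lambda_U(\chi(g))-\big(\lambda_U(\chi(g))\otimes\lambda_W(g)\big)J\big\|\le\eta\,l(g).$$
Multiply by $f(g)$ and sum over $g$. The homomorphism $g\mapsto(\chi(g),g)$ is injective, so (N1) yields $\|f\|_{G/M_r}\le\|f\|_G+\varepsilon$.
\end{proof}

{\bf Proof of Theorem \ref{spec}.} By (N3), the spectral radius of the image of $\mu$ on $G/M$ is $\|\mu\|_{G/M}$. If $\rho=\rho_0$, take $M=\{1\}$. Otherwise, start with $M_0=\{1\}$ and apply Lemma \ref{ivt} successively to the groups $G/M_{i-1}$ and to the images of $\mu$ and $E$. We obtain normal subgroups $M_0\le M_1\le\dots$ of $G$, disjoint from $E$, such that $G/M_i\in\K$ and
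$$\rho-1/i\le\|\mu\|_{G/M_i}<\rho\qquad(i\ge1).$$
For $M=\bigcup M_i$, property (N3) gives
$$\|\mu\|_{G/M}=\sup_k\sup_i\mu^{*2k}(M_i)^{1/2k}=\sup_i\|\mu\|_{G/M_i}=\rho.\qquad\Box$$

{\bf Proof of Corollary \ref{cayley}.} The $k$-regular tree has spectral radius $2\sqrt{k-1}/k$ \cite{K}. It covers every $k$-regular Cayley graph, so smaller values are impossible. This tree is the Cayley graph of the virtually free group $G=\la s_1,\dots,s_k\mid s_i^2=1\ra$. Apply Theorem \ref{spec} to the uniform measure on the generators, with $E$ consisting of all $s_i$ and all $s_is_j$ for $i\ne j$. $\Box$

\section{Normal subgroups with prescribed growth rate.}\label{presc}

Fix a subgroup $H\le F$. Let $\Gamma=\Gamma_H$, let $o$ be its vertex $H$, and let $C$ be a finite connected subgraph containing $o$, with $|C|$ vertices. We identify $H$ with $\pi_1(\Gamma,o)$ and put $H_0=\pi_1(C,o)$.

Extend a spanning tree of $C$ to a spanning tree of $\Gamma$. The corresponding free basis gives a decomposition $H=H_0*L$. For a path $\gamma$ in $\Gamma$, let $[\gamma]\in H$ be the element obtained by joining both ends of $\gamma$ to $o$ inside the tree. Then $[\gamma\gamma']=[\gamma][\gamma']$, and $[e]\in H_0$ for the edges $e$ of $C$.

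For a normal subgroup $M$ of $H_0$, denote by $N(M)$ its normal closure in $H$, and put
$$\beta(M)=\max(\alpha_{N(M)},\sqrt{\alpha_H}).$$
Let $N=N(M)$, so that $H/N=(H_0/M)*L$. The graph $\Gamma_N$ is a normal covering of $\Gamma$. A closed path $\gamma$ of $\Gamma$ has closed lifts if and only if $[\gamma]\in N$.

The {\it pieces} of $\Gamma_N$ are the components of the preimage of $C$ and the single vertices outside this preimage. Since $N$ is generated by conjugates of loops lying in pieces, contracting the pieces turns $\Gamma_N$ into a tree. So a path that leaves a piece along an edge $e$ can return to this piece only along $e^{-1}$.

Let $\PP$ be the set of reduced paths $\gamma$ in $\Gamma$, possibly of length $0$, with both ends in $C$ and with $[\gamma]\in H_0N$. The last condition means that a lift of $\gamma$ starts and ends in the same piece. Denote by $\bar\gamma$ the image of $[\gamma]$ in $H_0N/N=H_0/M$.

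Suppose $M'\ge M$ is another normal subgroup of $H_0$. A {\it lollipop} at a vertex $p$ of $\Gamma$ is a path $vIv^{-1}$, where $v$ is a reduced path from $p$ to $C$, and $I\in\PP$ is a closed path such that $\bar I$ is a nontrivial element of $M'/M$.

\begin{lemma}\label{peel}
Let $z>0$, and let $u$ be a function on the vertices of $\Gamma$ with values in $[0,1)$. For a path $\gamma$ with consecutive vertices $p_0,\dots,p_s$, put
$$\wt(\gamma)=z^s\prod_{i=0}^s(1-u(p_i))^{-1}.$$
Suppose that for every vertex $p$, the sum of $\wt(J)$ over all lollipops $J$ at $p$ is at most $u(p)$. Then
$$\sum_{w\in N(M')}z^{|w|}\le\sum_{w\in N(M)}\wt(w),$$
where elements of $H$ are regarded as reduced closed paths at $o$.
\end{lemma}

\begin{proof}
Write $N=N(M)$ and $N'=N(M')$. We first show that every $w\in N'$ can be obtained from an element of $N$ by successive insertions of lollipops.

Suppose $w\notin N$. Let $I$ be a shortest closed subpath of $w$ with $[I]\in N'\setminus N$. Lift it to a closed path in $\Gamma_{N'}$. The lift is a product of edges of its initial piece and of subpaths $eI_1e^{-1}$ with closed $I_1$. By the minimality of $I$, the projections of these subpaths give elements of $N$. Since $[I]\notin N$, the initial piece lies over $C$, and $[I]\in H_0N$. As $H_0\cap N'=M'$, we conclude that $I\in\PP$ and $\bar I$ is a nontrivial element of $M'/M$.

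Write $w=w_1vIv^{-1}w_2$ with $v$ as long as possible. Then $vIv^{-1}$ is a lollipop, and $w_1w_2$ is a shorter reduced closed path representing an element of $N'$. Induction on $|w|$ proves the assertion.

Define {\it decorated lollipops} recursively. One of depth at most $s+1$ is a lollipop with a finite, possibly empty, sequence of decorated lollipops of depth at most $s$ inserted at each of its vertices (counted with repetitions); there are none of depth $0$. By the assertion just proved, every $w\in N'$ is an element of $N$ with sequences of decorated lollipops inserted at its vertices.

Let $u_s(p)$ be the sum of $z^{\text{length}}$ over the decorated lollipops of depth at most $s$ at $p$. Then $u_0=0$. If $u_s\le u$, then the sequences that can be inserted at a vertex $p'$ contribute at most $(1-u(p'))^{-1}$. Hence $u_{s+1}(p)\le\sum_J\wt(J)\le u(p)$. So $u_s\le u$ for all $s$. Summing in the same way over the insertions into the elements of $N$, we obtain the lemma.
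\end{proof}

\begin{lemma}\label{step}
Suppose $H_0/M\in\K$ and $\beta(M)<\beta_1<\beta_2<\alpha_{H_0}$. Then there is a normal subgroup $M'\ge M$ of $H_0$ such that $H_0/M'\in\K$ and $\beta_1<\beta(M')\le\beta_2$.
\end{lemma}

\begin{proof}
Put $G=H_0/M$ and $N=N(M)$. Let $z_1=1/\beta_2$, and fix numbers $z_2$ and $z$ with $z_1<z_2<z<1/\beta_1$. Then
\begin{equation}\label{zs}
z\alpha_N<1,\qquad z^2\alpha_H<1,\qquad z\alpha_{H_0}>1.
\end{equation}
Choose $n\ge1$ so large that
\begin{equation}\label{tail}
|C|^2\sum_{j\ge n}z^j\sum_{i\le j+2|C|}(i+1)^3\beta_1^i<\frac14.
\end{equation}

{\bf A test function.} Cut a path from $\PP$ at all the moments when its lift is in the initial piece. The resulting {\it atoms} are edges of $C$ and excursions out of the piece. An excursion $\gamma$ is closed in $\Gamma_N$, so $\bar\gamma=1$. By Lemma \ref{paths}, there are at most $|C|(j+1)^2\alpha_N^j$ excursions of length $j$.

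A {\it block} is a path from $\PP$ of length at least $n$ which becomes shorter than $n$ when its last atom is removed. Put
$$f=\sum_{\text{blocks }\gamma}z^{|\gamma|}\bar\gamma,\qquad f_0=\sum_{\gamma\in\PP,\ |\gamma|<n}z^{|\gamma|}\bar\gamma.$$
The coefficients of $f$ are finite because $z\alpha_N<1$. Its support in $G$ is finite, since for a block $\gamma$ the element $\bar\gamma$ is determined by the first $n$ edges.

Every path from $\PP$ is a product of blocks and of a path from $\PP$ shorter than $n$. Hence, coefficient by coefficient,
\begin{equation}\label{geom}
\sum_{\gamma\in\PP}z^{|\gamma|}\bar\gamma\le\sum_{k\ge0}f^{*k}*f_0.
\end{equation}
It follows that $|f|\ge1$. Otherwise $\sum_{h\in H_0}z^{|h|}$ would converge, contrary to (\ref{zs}).

A path $\gamma\in\PP$ of length $j$ is determined by its two ends and by the element $[\gamma]$, whose length is at most $j+2|C|$. For every normal subgroup $M'\ge M$ of $H_0$, the group $H_0/M'$ embeds in $H/N(M')$. So (N1), (N2), Lemma \ref{sphere} and (\ref{tail}) show that
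\begin{equation}\label{lower}
\beta(M')\le\beta_1\quad\Longrightarrow\quad\|f\|_{H_0/M'}<1/4.
\end{equation}
In particular, $\|f\|_G<1/4$.

\medskip
{\bf The choice of $M'$.} Choose $\theta\in(0,1)$ with $z_1(1-\theta)^{-2}\le z_2$. Then choose $R$ so large that
\begin{equation}\label{R}
\Big(|C|\sum_{j\ge0}(j+1)^2\alpha_H^jz_2^{2j}\Big)\cdot2|f_0|\,(z_2/z)^R\le\theta.
\end{equation}
The series converges by (\ref{zs}). Let $E$ be the finite set of all nontrivial elements $\bar\gamma$, where $\gamma\in\PP$ and $|\gamma|<R$. Lemma \ref{ivt}, with $c=\varepsilon=1/4$, gives a normal subgroup $M'/M$ of $G$ disjoint from $E$ such that $H_0/M'\in\K$ and
$$1/4\le\|f\|_{H_0/M'}\le1/2.$$
By (\ref{lower}), we have $\beta(M')>\beta_1$.

\medskip
{\bf The upper bound.} Map both sides of (\ref{geom}) to $H_0/M'$ and compare the coefficients at the identity. A coefficient does not exceed the norm, so
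$$\sum_{I\in\PP,\ \bar I\in M'/M}z^{|I|}\le\sum_{k\ge0}2^{-k}|f_0|=2|f_0|.$$
In a lollipop $vIv^{-1}$ we have $|I|\ge R$, by the choice of $E$. For a given origin, there are at most $|C|(j+1)^2\alpha_H^j$ possible paths $v$ of length $j$, by Lemma \ref{paths}. So by (\ref{R}), the sum of $z_2^{|J|}$ over the lollipops $J$ at any vertex is at most $\theta$.

Apply Lemma \ref{peel} with the number $z_1$ and the constant function $u=\theta$. Its hypothesis holds, since $\wt(\gamma)\le z_2^{|\gamma|}$ for every path of positive length. We get
$$\sum_{w\in N(M')}z_1^{|w|}\le(1-\theta)^{-1}\sum_{w\in N}z_2^{|w|}<\infty.$$
Thus $\alpha_{N(M')}\le1/z_1=\beta_2$. Since also $\sqrt{\alpha_H}<\beta_2$, the lemma is proved.
\end{proof}

{\bf Proof of Theorem \ref{rel}.} If $\alpha=\alpha_H$, take $N=H$. Otherwise, Lemma \ref{paths} (2) allows us to choose $C$ so that $\alpha_{H_0}>\alpha$. For $M_0=\{1\}$ we have $H_0/M_0\in\K$ and $\beta(M_0)=\sqrt{\alpha_H}<\alpha$. Repeated application of Lemma \ref{step} gives normal subgroups $M_0\le M_1\le\dots$ of $H_0$ with $H_0/M_i\in\K$ and
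$$\max(\sqrt{\alpha_H},\,\alpha-1/i)<\beta(M_i)<\alpha\qquad(i\ge1).$$
In particular, $\alpha_{N(M_i)}=\beta(M_i)$ for $i\ge1$. The union $N=\bigcup_iN(M_i)$ is normal in $H$, and $\alpha_N=\alpha$ by Lemma \ref{paths} (2). $\Box$

\medskip

{\bf Proof of Corollary \ref{series} and Theorem \ref{main}.} The corollary follows from Theorem \ref{rel} by induction on $\ell$. If $(2m-1)^{2^{-\ell}}<\alpha\le2m-1$, then $\alpha=(2m-1)^{s^\ell}$ for some $s\in(1/2,1]$. The numbers $\alpha_i=(2m-1)^{s^i}$ satisfy the hypothesis of the corollary. The resulting subgroup $H_\ell$ is $\ell$-subnormal and has growth rate $\alpha>1$, so it is nontrivial. No other values occur, by Theorem \ref{ols}. $\Box$

\section{The left endpoint.}\label{left}

{\bf Proof of Theorem \ref{endp}.} Put $q=2m-3\ge3$. The graph $\Gamma=\Gamma_H$ is a $(q+1)$-regular tree with an $x$-loop at every vertex. Write $|p,p'|$ for the distance between vertices, and $|p|=|p,o|$. Let $\GG_t(p,p')$ be the sum of $t^{|v|}$ over the reduced paths $v$ from $p$ to $p'$.

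We first compute $\GG_t$, using the standard calculation behind the cogrowth formula \cite{Gr}. Let $A$ be the adjacency operator of the tree, so that $2+A$ is that of $\Gamma$. The three-term recursion for the numbers of reduced paths gives, for small $t>0$,
$$\GG_t=(1-t^2)\big(1-t(2+A)+(q+2)t^2\big)^{-1}.$$
For $0<s<q^{-1/2}$, the operator $(s^{-1}+qs-A)^{-1}$ has entries $s^{|p,p'|+1}/(1-s^2)$. Hence
$$\GG_t(p,p')=\frac{1-t^2}{t}\cdot\frac{s^{|p,p'|+1}}{1-s^2},\quad\text{where }\ s^{-1}+qs=t^{-1}+(q+2)t-2.$$

Since $2\sqrt{q+2}<2+2\sqrt q$, the equation $t^{-1}+(q+2)t-2=2\sqrt q$ has two distinct positive roots. Let $t_0$ be the smaller one; then $t_0<1$. The function $s=s(t)$ is analytic on $(0,t_0)$. It has a square root singularity at $t_0$, where it tends to $q^{-1/2}$. By Pringsheim's theorem, the series $\GG_t(p,p')$ have radius of convergence $t_0$. Thus $\alpha_H=1/t_0$, and by monotone convergence
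$$\GG(p,p'):=\GG_{t_0}(p,p')=c\,q^{-|p,p'|/2}$$
for a constant $c>0$.

At most $2q^j$ vertices $p'$ are at distance $j$ from the geodesic $[o,p]$ and project to its point at distance $i$ from $o$. For these vertices, $|p,p'|=|p|-i+j$ and $|p'|=i+j$. Therefore
\begin{equation}\label{3G}
\sum_{p'}\GG(p,p')\,q^{-|p'|/2}\,\GG(p',o)\le2c^2q^{-|p|/2}\sum_{i,j\ge0}q^{-(i+j)/2}=c_1\GG(p,o),
\end{equation}
where $c_1$ does not depend on $p$.

Put $z=\sqrt{t_0}$, and fix $\delta\in(0,1/10]$ such that $3\delta c_1\le1/2$ and $z<1-\delta$. Let $u(p)=\delta q^{-|p|/2}$. Then $(1-u)^{-2}\le1+3u$. For a reduced path $v$ from $p$ to $o$, expand the product of the numbers $1+3u(p_i)$ over its vertices $p_i$, and cut $v$ at the vertices selected by each term. As in the usual perturbation series for a Green function, repeated use of (\ref{3G}) gives
$$\sum_vt_0^{|v|}\prod_i(1-u(p_i))^{-2}\le\sum_{k\ge0}(3\delta c_1)^k\,\GG(p,o)\le2c\,q^{-|p|/2}.$$

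Now use the notation of Section \ref{presc}, where $C$ is the $x$-loop at $o$, $H_0=\la x\ra$, $M=\{1\}$ and $M'=\la x^d\ra$. In a lollipop $vIv^{-1}$, the path $I$ goes $jd$ times around this loop in one of the two directions, for some $j\ge1$. So the sum of $\wt(J)$ over the lollipops at $p$ is at most
$$4c\,q^{-|p|/2}\sum_{j\ge1}\Big(\frac z{1-\delta}\Big)^{jd}.$$
If $d$ is large enough, this is at most $u(p)$ for all $p$. Lemma \ref{peel} then gives $\sum_{w\in N}z^{|w|}\le(1-\delta)^{-1}$ for $N=N(M')=\la x^d\ra^H$. Hence $\alpha_N\le1/z=\sqrt{\alpha_H}$. The opposite inequality holds for every nontrivial normal subgroup of $H$, as recalled in the Introduction. $\Box$

\end{document}
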